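# The zero-noise limit of conditioned random dynamics near Julia sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We perturb an arbitrary rational map by noise of size ε and condition the resulting Markov chain to stay near the Julia set. We prove that the survival rate converges to $e^{P(2)}$ as ε → 0, where $P$ is the geometric pressure. With the weight $|f'|^{2-t}$, $0<t\le2$, the limit is $e^{P(t)}$. Below the freezing point of $P$, the quasi-ergodic measures converge to the equilibrium state, and the conditioned Lyapunov exponents converge to its exponent. No hyperbolicity and no condition on critical orbits is assumed. The proof also shows that this equilibrium state exists for every rational map, as conjectured by Dobbs.

## 1. Introduction

Castro, Lamb, Olicón-Méndez and Rasmussen [CLOR] constructed quasi-stationary and quasi-ergodic measures for absorbed Markov chains, in order to treat bounded noise near repellers. One of their examples is $z^2+c$ with additive noise, conditioned to stay near the Julia set. We determine what this conditioned dynamics sees as the noise vanishes.

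### Setting

Let $f$ be a rational map of degree $d\ge2$, with Julia set $J$ and critical set Crit. Fix a smooth conformal metric on the sphere. It defines the distance $|x-y|$, the area $A$ and the norm $|f'|$. Let $U$ be an open neighbourhood of $J$ whose closure contains no attracting periodic point.

Given $X_n$, let $X_{n+1}$ be uniformly distributed in $B(f(X_n),\varepsilon)$. For a polynomial, a metric that is Euclidean on a large disc gives the noise of [CLOR].

An *ε-chain* is a sequence with $|f(x_j)-x_{j+1}|<\varepsilon$. Let $U_\varepsilon$ be the open set of points lying on ε-chains in $U$ that begin and end in $J$. This is the communicating class of $J$. Let $M=M_\varepsilon$ be any Borel set with $U_\varepsilon\subset M\subset U$, and let τ be the exit time from $M$. For $0<t\le2$ put

$$D_n=\prod_{j=1}^n|f'(X_j)|,\qquad Z_n(x)=\mathbb E_x[D_n^{2-t};\tau>n],\qquad \lambda_\varepsilon(t)=\lim_{n}\ \sup_x Z_n(x)^{1/n}.$$

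The conditioned law is $\mathbb Q_{x,n}(E)=\mathbb E_x[D_n^{2-t};E,\tau>n]/Z_n(x)$. For $t=2$ these are the ordinary survival rate and $\mathbb P_x(E\mid\tau>n)$. For $t<2$ the weight is a soft killing, as in [BCL].

When $M=U_\varepsilon$ there are a unique quasi-stationary measure and a unique quasi-ergodic measure $\nu_{t,\varepsilon}$ (see §3). The latter is the limit of the $\mathbb Q_{x,n}$-expectation of $\frac1n\sum_{j=1}^n\delta_{X_j}$.

For an invariant probability μ, let $h(\mu)$ be its entropy and $\chi(\mu)=\int\log|f'|\,d\mu$. With μ ranging over the invariant probabilities on $J$, put

$$P(t)=\sup_\mu\,(h(\mu)-t\chi(\mu)),\qquad \chi_{\inf}=\inf_\mu\chi(\mu),\qquad t_+=\sup\{t:P(t)>-t\chi_{\inf}\}.$$

A measure attaining $P(t)$ is an *equilibrium state*, and $t_+\in(0,\infty]$ is the *freezing point*. The map is *topological Collet–Eckmann* (TCE) if $\chi_{\inf}>0$. Otherwise $\chi_{\inf}=0$, and $t_+$ is the first zero of $P$.

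### Previous results

Kifer [K] identified zero-noise limits of principal eigenvalues with a pressure, under hyperbolicity assumptions. Bassols-Cornudella, Castro and Lamb [BCL] proved that quasi-ergodic measures converge to equilibrium states on uniformly expanding repellers, and [BC] treats uniformly hyperbolic sets. They call this *conditioned stochastic stability*. For Julia sets, these results cover only hyperbolic maps. Stochastic stability with critical points is known in settings without escape, for instance for interval maps satisfying a summability condition [S]. I know of no earlier result of the conditioned kind for a repeller containing critical points.

On the deterministic side, Przytycki and Rivera-Letelier [PRL] proved existence of equilibrium states and analyticity of $P$ on $(0,t_+)$ for a large class of maps, including all TCE maps. Their main theorem assumes small nice couples and expansion away from the critical points. Dobbs [D, §1.3] proved uniqueness in general. He conjectured existence for all rational maps and all $t$ below the first zero of $P$.

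### New results

**Theorem A.** For every rational map and every $t\in(0,2]$,
$$\lim_{\varepsilon\to0}\log\lambda_\varepsilon(t)=P(t).$$

**Theorem B.** Let $f$ be any rational map, $t\in(0,2]$ and $t<t_+$. Then there is exactly one equilibrium state $\nu_t$. Let ψ be continuous, or let $\psi=\log|f'|$. For every α > 0 there is γ > 0 such that, for all small ε, all $x\in J$ and all large $n$,
$$\mathbb Q_{x,n}\Big(\Big|\frac1n\sum_{j=1}^n\psi(X_j)-\int\psi\,d\nu_t\Big|>\alpha\Big)\le e^{-\gamma n}.$$
Consequently, as ε → 0, we have $\nu_{t,\varepsilon}\to\nu_t$ weakly and $\int\log|f'|\,d\nu_{t,\varepsilon}\to\chi(\nu_t)>0$.

**Corollary C.** Let $\kappa_\varepsilon=-\log\lambda_\varepsilon(2)$ be the escape rate.

1. The limit of $\kappa_\varepsilon$ is positive if and only if $f$ is TCE and $J\ne\hat{\mathbb C}$.
2. If $t_+>2$, the Kantz–Grassberger relation [KG] holds in the limit:
$$\lim_{\varepsilon\to0}\kappa_\varepsilon=(2-\dim_H\nu_2)\,\lim_{\varepsilon\to0}\int\log|f'|\,d\nu_{2,\varepsilon}.$$
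3. Every TCE map with $J=\hat{\mathbb C}$ is stochastically stable: its stationary measures converge to its absolutely continuous invariant probability.

**Corollary D (Dobbs's conjecture).** Every rational map has a unique equilibrium state for each $t\in(0,t_+)$. Moreover, $P$ is $C^1$ on $(0,t_+)$.

Theorem A includes maps with parabolic or Cremer points, rotation domains, and Julia sets of positive area. Its analogue for general smooth maps is false. Near a figure-eight attractor nothing escapes, although entropy minus the positive exponent is negative.

The condition $t_+>2$ holds, for example, for all subhyperbolic polynomials with connected Julia set (Makarov and Smirnov; see [PRL, §1.2]). The restriction $t<t_+$ in Theorem B cannot be dropped, since a TCE map has no equilibrium state for $t>t_+$ [IR]. We do not identify the limiting measures when $t\ge t_+$, and we treat only the noise and weights defined above.

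The main difficulty is that $-\log|f'|$ is unbounded, so Lyapunov exponents can jump in weak limits. We exclude this by an exponential moment bound for close approaches to the critical set (Proposition 6). The decomposition in §5 is inspired by the neutral blocks of Buzzi, Crovisier and Sarig [BCS] and related work of Burguet. Section 6 uses Przytycki's safe points and the count of bad pull-backs from [PRL].

## 2. Preliminaries

We use the following known facts.

* **(F1)** For each $r>0$ there is $m$ with $f^m(J\cap B(x,r))=J$ for all $x\in J$.
* **(F2)** Invariant measures on $J$ have $\chi\ge0$ [P]. An ergodic measure with $h>0$ has $\chi>0$, and one with $\chi>0$ has dimension $h/\chi$ [PU].
* **(F3)** Entropy is upper semicontinuous on invariant measures [L].
* **(F4)** For $t>0$, $P(t)$ is the supremum of the topological pressures of $-t\log|f'|$ over compact invariant expanding subsets of $J$ [PRS2].
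* **(F5)** If $f$ is TCE, there are $r_0>0$ and $\theta<1$ such that every component of $f^{-n}(B(x,r_0))$, $x\in J$, has diameter at most $C\theta^n$ [PRS1].
* **(F6)** For $t\ge0$ there is at most one ergodic equilibrium state with $\chi>0$ [D].

Property (F5) excludes parabolic and rotation domains. So the Fatou set of a TCE map consists of attracting basins. For any $f$, an ergodic measure on $\overline U\setminus J$ lives in a cycle of rotation domains and has $h=\chi=0$. Hence

$$h(\mu)-t\chi(\mu)\le P(t)\quad\text{for all invariant }\mu\text{ on }\overline U,\tag{2.1}$$

and for $t<t_+$ equality forces $\mu(J)=1$.

**Conventions.** We write $P=P(t)$, $s=2-t$ and $L=\max(2,\sup|f'|)$. The parameter $\eta\in(0,1)$ is small, and constants in $O(\eta)$ depend only on $f$ and $t$. Constants $C,c>0$ may depend on parameters already fixed, but not on ε or $n$. Constants $C_\varepsilon,c_\varepsilon$ may also depend on ε, which is always chosen last.

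No critical point in $\overline U$ is periodic. By continuity, for each σ > 0 there is $r>0$ such that

$$\text{an $r$-chain of $n$ points in $U$ has at most $2d+\sigma n$ points in } B(\mathrm{Crit},r).\tag{2.2}$$

We also use the usual binomial estimate. Given $B\ge1$ and η, for σ small,

$$\sum_{S\subset\{1,\dots,n\},\ |S|\le2d+\sigma n}B^{|S|}\le Ce^{\eta n}.\tag{2.3}$$

The same bound holds when $S$ ranges over families of disjoint subintervals of $\{1,\dots,n\}$, each longer than a sufficiently large $T$.

**Lemma 1.** There is $C_0\ge2$, independent of η, and for each η a function $\Gamma:\hat{\mathbb C}\to[1,C_0]$, such that for all small ρ:

1. $\prod_j\Gamma(x_j)\le Ce^{\eta n}$ along every ρ-chain $x_1,\dots,x_n$ in $U$.
2. If $|x-z|\le\min(\rho,\operatorname{dist}(x,\mathrm{Crit}))$, then $|f(x)-f(z)|\le\Gamma(x)|f'(x)|\,|x-z|$.
3. If $\delta=|x-y|\le\rho$ and $y$ is a preimage of $f(y)$ nearest to $x$, then $\delta\sup_{B(y,\delta)}|f'|\le\Gamma(y)|f(x)-f(y)|$.

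*Proof.* Put $\Gamma=C_0$ on $B(\mathrm{Crit},r)$ and $\Gamma=e^{\eta/2}$ elsewhere. For small $r$, (2.2) gives (1). Outside $B(\mathrm{Crit},r)$, (2) and (3) follow from conformality and uniform continuity.

Near a critical point, use bi-Lipschitz coordinates in which $f(z)=z^k$. In (2) we have $|z|\le C|x|$, which gives the claim. In (3), let $\zeta\ne1$ be a $k$-th root of unity. The choice of $y$ gives $|x-\zeta y|\ge c|x-y|$. The triangle inequality then gives $|x-\zeta y|\ge c'(|y|+|x-y|)$. Therefore
$$|x^k-y^k|\ge c''|x-y|\,(|y|+|x-y|)^{k-1},$$
which is (3). These constants depend only on $f$. ∎

A *ρ-tube* is a set of sequences of the form $\{|x_j-z_j|\le\rho\text{ for }1\le j\le n\}$.

**Lemma 2.** Given η, for small ρ, all $\varepsilon\le\rho$, all $x$ and every ρ-tube $\mathcal T$,
$$\mathbb E_x[D_n^2;\,(X_1,\dots,X_n)\in\mathcal T\cap U^n]\le C\varepsilon^{-2}e^{\eta n}.$$

*Proof.* Let $p_j$ be the density of $X_j$, weighted by $D_{j-1}^2$ and restricted by the conditions at times before $j$. Then $p_1\le C\varepsilon^{-2}$. Since $|f'|^2$ is the Jacobian of $f$, a change of variables gives
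$$\sup p_{j+1}\le(1+C\varepsilon^2)\,m_j\sup p_j,$$
where $m_j\le d$ is the maximal multiplicity of $f$ on $\overline B(z_j,\rho)$. For small ρ, $m_j=1$ unless this ball lies in $B(\mathrm{Crit},r)$. If the event is nonempty, (2.2) bounds the number of such $j$. Finally, the expectation is at most $C\sup p_n$. ∎

For continuous ψ, let $\Pi(\psi)$ be the supremum of $h(\mu)+\int\psi\,d\mu$ over invariant μ on $\overline U$.

**Lemma 3.** Given ψ, ρ and η, for small ε the ε-chains of $n$ points in $U$ can be divided into classes, each contained in a ρ-tube, with
$$\sum_{\text{classes}}\ \sup\ \exp\sum_j\psi(x_j)\le Ce^{n(\Pi(\psi)+\eta)}.$$

*Proof.* Decrease ρ so that ψ changes by at most η/2 over distances at most ρ. Let $\Lambda=\bigcap_{j\ge0}f^{-j}\overline U$. The variational principle gives $N$ and an $(N,\rho/2)$-spanning set $S\subset\Lambda$ with
$$\sum_{z\in S}\exp\sum_{j<N}\psi(f^jz)\le e^{N(\Pi(\psi)+\eta/2)}.$$
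By compactness there is $N'\ge N$ such that, for small ε, the first $N$ points of any ε-chain of $N'$ points in $U$ follow an orbit in Λ within ρ/2. Cut a chain into blocks of length $N$ and label each by a point of $S$. The last points, at most $N'$ of them, are labelled by a ρ-net. The labels define the classes. ∎

## 3. A comparison lemma and the lower bound

**Lemma 4.** Given η, let ρ be small and $\varepsilon\le\rho$. Let $y_1,\dots,y_n$ be an orbit of $f$, and let $a_1,\dots,a_{n-1}>0$.

(a) From any starting point, the probability that
$$|X_j-y_j|\le\rho\quad(j\le n),\qquad |f(X_j)-y_{j+1}|\ge a_j|X_j-y_j|\quad(j<n)$$
is at most $C_\varepsilon e^{\eta n}\prod a_j^{-2}$.

(b) Suppose $|f'|\le a_j$ on $B(y_j,\rho)$, and that the numbers $R_n=\varepsilon/L$, $R_j=(R_{j+1}+\varepsilon)/a_j$ are at most ρ. If $X_1$ is uniform in $B(y_1,\varepsilon/2)$, then $|X_j-y_j|<R_j$ for all $j\le n$ with probability at least $c_\varepsilon e^{-\eta n}\prod a_j^{-2}$.

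*Proof.* Let $\mathcal A_r$ denote averaging over discs of radius $r$ in $\mathbb R^2$. It preserves integrals. It also preserves the class of nonnegative radially nonincreasing functions, because the area of the intersection of two discs decreases with the distance between their centres.

Use the exponential chart at $y_{j+1}$. It is $q$-bi-Lipschitz on the ball of radius 3ρ, with $q\to1$ as ρ → 0. Suppose $f(x)$ has coordinate $w$, with $|w|\le2\rho$. Given $X_j=x$, the law of $X_{j+1}$ is at most $e^\eta$ times the uniform law on the disc of radius $q\varepsilon$ about $w$. It is at least $e^{-\eta}$ times the uniform law on the disc of radius $\varepsilon/q$ about $w$.

In each part, let $u_j(x)$ be the probability, given $X_j=x$, that the conditions with index at least $j$ hold.

(a) Put $V_n=1_{\{|v|\le\rho\}}$ and $V_j(v)=e^\eta(\mathcal A_{q\varepsilon}V_{j+1})(a_jv)$. These functions are radially nonincreasing. Where $u_j(x)>0$ we have $|w|\ge a_j|x-y_j|$. Downward induction therefore gives $u_j(x)\le V_j(|x-y_j|)$. The probability is at most
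$$C_\varepsilon\int V_1=C_\varepsilon\,\pi\rho^2e^{\eta(n-1)}\prod a_j^{-2}.$$

(b) Put $V_n=1_{\{|v|<R_n\}}$ and $V_j(v)=e^{-\eta}(\mathcal A_{\varepsilon/q}V_{j+1})(a_jv)$. Then $V_j$ vanishes for $|v|\ge R_j$. For $|x-y_j|<R_j$ we have $|w|\le a_j|x-y_j|\le2\rho$. Induction gives $u_j(x)\ge V_j(|x-y_j|)$. By monotonicity, the disc of radius ε/2 carries at least the fraction $(\varepsilon/2\rho)^2$ of $\int V_1$. ∎

By (F1), for all large $m$ (depending on ε), any two points of $J$ are joined by an (ε/2)-chain in $J$ with $m$ steps. For small ε we also have $B(J,\varepsilon/L)\subset U_\varepsilon$.

This gives the existence statement in §1. On $U_\varepsilon$ the weighted chain has a bounded kernel $k$, and for any $x,y$ we have $k^{(n)}(x,y)>0$ for all large $n$. So every power of the associated operator on $L^2(U_\varepsilon)$ is compact, positive and irreducible. By the Jentzsch–Perron theorem (see [CLOR, §4]), the leading eigenvalue is simple and strictly dominant. Thus $\lambda_\varepsilon(t)^{-n}k^{(n)}(x,y)\to u(x)v(y)$ uniformly, with $u>0$. After normalisation, $v\,dA$ is the quasi-stationary measure and $uv\,dA$ is the quasi-ergodic measure.

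**Proposition 5.** Given η, for small ε and all $x\in J$, we have $\liminf_n\frac1n\log Z_n(x)\ge P-O(\eta)$.

*Proof.* By (F4), there is an expanding set $H\subset J$ such that, for small ρ and large $n$, some $(n,2\rho)$-separated set $S_n\subset H$ satisfies
$$\sum_{y\in S_n}|(f^n)'(y)|^{-t}\ge e^{n(P-\eta)}.$$
Take ρ so small that $B(J,\rho)\subset U$ and $|f'|$ varies by a factor at most $e^\eta$ on ρ-balls centred in $H$.

For $y_1\in S_n$, apply Lemma 4(b) with $a_j=e^\eta|f'(y_j)|$. Uniform expansion gives $R_j\le C\varepsilon\le\rho$. The chains obtained lie in $U_\varepsilon$, and they are disjoint for different $y_1$. Their expected weight is at least $c_\varepsilon e^{-O(\eta)n}|(f^n)'(y_1)|^{-t}$.

It remains to start from $x$. Take the connecting (ε/2)-chains of $m$ steps from $x$. Thicken their intermediate points by $\varepsilon/2L$ and their last point by ε/2. This shows that the law of $X_m$, weighted by $D_{m-1}^{s}$ and killed at earlier exits from $U_\varepsilon$, has density at least $c_\varepsilon$ on $B(J,\varepsilon/2)$. Now sum over $S_n$. ∎

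In particular $P(2)\le0$, because $\lambda_\varepsilon(2)\le1$.

## 4. The key estimate and the proofs of the theorems

Put
$$\ell=\log(L/|f'|)\ge0,\qquad \ell_K=\ell\,1_{\{\ell>K\}},\qquad g_K=\max(\log|f'|,\ \log L-K).$$
The function $g_K$ is continuous, and $\log|f'|\le g_K\le\log|f'|+\ell_K$ off Crit. By (2.1), $\Pi(-tg_K)\le P$.

**Proposition 6.** Let $t\in(0,2]$ and $t<t_+$. There is β > 0 with the following property. For every η there is $K$ such that, for small ε and all $x$ and $n$,
$$\mathbb E_x\Big[D_n^{s}\exp\Big(\beta\sum_{j=1}^n\ell_K(X_j)\Big);\ X_1,\dots,X_n\in U\Big]\le C_\varepsilon e^{n(P+\eta)}.$$
If $f$ is TCE and $t_+\le t\le2$, the same bound holds with β = 0.

We prove this in §5 when $P>0$, and in §6 when $f$ is TCE. These two cases cover the statement.

**Proof of Theorem A.** Propositions 5 and 6 give the result unless $f$ is not TCE and $t\ge t_+$. In that case $P(t)=0$. For $0<t'<t_+$, Hölder's inequality gives
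$$\log\lambda_\varepsilon(t)\le\frac{2-t}{2-t'}\log\lambda_\varepsilon(t').$$
So $\limsup_\varepsilon\log\lambda_\varepsilon(t)\le P(t')$, which tends to 0 as $t'\uparrow t_+$. Proposition 5 gives the lower bound. ∎

**Proof of Theorem B.** Call a sequence of events $E_n$ *negligible* if there is γ > 0 such that, for small ε,
$$\sup_x\mathbb E_x[D_n^s;E_n,\tau>n]\le C_\varepsilon e^{n(P-\gamma)}.$$
Finite unions of negligible events are negligible. By Proposition 5, negligible events satisfy $\mathbb Q_{x,n}(E_n)\le e^{-\gamma n/2}$ for small ε, $x\in J$ and large $n$. In particular the whole space is not negligible. By Proposition 6 and Markov's inequality, for each α > 0 and all large $K$,

$$\Big\{\sum_{j}\ell_K(X_j)>\alpha n\Big\}\ \text{ is negligible.}\tag{4.1}$$

*Claim.* If a probability ξ on $\overline U$ is not an equilibrium state, it has a weak neighbourhood $\mathcal N$ such that $\{\frac1n\sum_j\delta_{X_j}\in\mathcal N\}$ is negligible.

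By (F3) and convex duality, $\inf_\varphi(\Pi(\varphi)-\int\varphi\,d\xi)$, taken over continuous φ, equals $h(\xi)$ if ξ is invariant and $-\infty$ otherwise. If ξ is invariant, (2.1) lets us choose α with $h(\xi)-t\chi(\xi)+t\alpha<P$. Otherwise take α = 1. Choose $K$ as in (4.1). Since $g_K\ge\log|f'|$, in both cases there is φ with
$$P_1:=\Pi(\varphi)-\int\varphi\,d\xi-t\int g_K\,d\xi+t\alpha<P.$$

Let $\mathcal N$ consist of the measures whose integrals of φ and $g_K$ are within η of those of ξ. Take ρ from Lemma 2. By Lemma 3, the chains with empirical measure in $\mathcal N$ are covered by at most $C\exp n(\Pi(\varphi)-\int\varphi\,d\xi+2\eta)$ tubes. On these chains, outside the event (4.1),
$$D_n^s\le D_n^2\exp n\Big(-t\int g_K\,d\xi+t\alpha+t\eta\Big).$$
By Lemma 2 their total contribution is at most $C_\varepsilon e^{n(P_1+O(\eta))}$. Taking η small proves the claim.

If there were no equilibrium state, the claim and compactness would make the whole space negligible. So one exists. Almost all its ergodic components are equilibrium states, with $h=P+t\chi\ge P+t\chi_{\inf}>0$. By (F2) and (F6), the equilibrium state $\nu_t$ is unique and ergodic, and $\chi(\nu_t)>0$.

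For continuous ψ, apply the claim to the compact set $\{\xi:|\int\psi\,d\xi-\int\psi\,d\nu_t|\ge\alpha\}$. The deviation event is then negligible. For $\psi=\log|f'|$, combine the case $\psi=g_K$ with (4.1), using $\int g_K\,d\nu_t\to\chi(\nu_t)$.

Taking expectations and letting $n\to\infty$ gives $\nu_{t,\varepsilon}\to\nu_t$. For small ε, the estimate for $\log|f'|$ gives $\int g_K\,d\nu_{t,\varepsilon}\ge\chi(\nu_t)-\alpha$ for every $K$ at once. Hence $\int\log|f'|\,d\nu_{t,\varepsilon}\ge\chi(\nu_t)-\alpha$. The opposite bound in the limit follows from upper semicontinuity of $\log|f'|$. ∎

**Proof of Corollary C.** By Theorem A, $\kappa_\varepsilon\to-P(2)$. This limit is zero if $f$ is not TCE, and also if $J=\hat{\mathbb C}$, since then nothing escapes. In the remaining case $\dim_HJ<2$ ([PR]; see also [PRS1]). Then (F2) gives $P(2)\le-(2-\dim_HJ)\chi_{\inf}<0$. This proves (1).

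Part (2) follows from Theorem B and $-P(2)=2\chi(\nu_2)-h(\nu_2)=(2-\dim_H\nu_2)\chi(\nu_2)$.

In (3), $P(2)=0>-2\chi_{\inf}$, so Theorem B applies, and $\nu_{2,\varepsilon}$ is the stationary measure. Since $h(\nu_2)=2\chi(\nu_2)>0$, the measure $\nu_2$ is absolutely continuous by the main theorem of [D]. ∎

**Proof of Corollary D.** The TCE case is in [PRL]. Otherwise $t_+\le2$, and Theorem B gives existence and uniqueness.

Fix $t\in(0,t_+)$ and α > 0, and put $\chi=\chi(\nu_t)$. The event $|\frac1n\log D_n-\chi|>\alpha$ is negligible, with some exponent γ. For small $|u|$, split $\mathbb E_x[D_n^{s-u};\tau>n]$ according to this event, and apply Cauchy–Schwarz on it. Theorem A gives
$$P(t+u)\le\max\Big\{P(t)-u\chi+\alpha|u|,\ \tfrac12\big(P(t)-\gamma+P(t+2u)\big)\Big\}.$$
By continuity, the second entry is less than $P(t+u)$ for small $|u|$. Also $P(t+u)\ge P(t)-u\chi$. Hence $P'(t)=-\chi$. A differentiable convex function is $C^1$. ∎

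## 5. Proposition 6 when $P>0$

Here $f$ is arbitrary, and $s>0$ because $P(2)\le0$. We follow a length scale along the chain. Long intervals on which this scale stays small turn out to carry almost no entropy.

Fix η and take Γ from Lemma 1. Take ρ small enough for Lemmas 1 and 2 and for the count in Step 3. Put
$$a(x)=e^\eta\Gamma(x)|f'(x)|,\qquad L_1=eC_0L,\qquad \beta=\min\Big(s,\frac{P}{2\log L_1}\Big),\qquad\varepsilon'=\frac{\varepsilon}{1-e^{-\eta}}.$$
Then β does not depend on η, and $|f'|\le a\le(L_1/L)|f'|\le L_1$. For $u\ge0$ we have

$$e^{-\eta}u+\varepsilon\le\max(u,\varepsilon').\tag{5.1}$$

**Step 1: excursions.** Let $x_1,\dots,x_n$ be an ε-chain in $U$. We may assume it avoids Crit, as this holds almost surely. Define
$$R_1=\varepsilon',\qquad R_{k+1}=\min\{\rho,\max(\varepsilon',a(x_k)R_k)\},\qquad \Delta_k=|f'(x_k)|\frac{R_k}{R_{k+1}},$$
and put $\Delta_I=\prod_{k\in I}\Delta_k$.

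Call $k$ *marked* if $R_k\in\{\varepsilon',\rho\}$. An *excursion* is an interval $[i,j)$ between consecutive marked times with $R_j=\rho$. A *run* is a maximal union of adjacent excursions. Times in no run are *passive*.

The first excursion of a run starts at scale ε′. Its length is therefore at least $l_\varepsilon=\log(\rho/\varepsilon')/\log L_1$, which tends to infinity as ε → 0. All other excursions start at scale ρ.

At a passive time, $R_{k+1}\ge a(x_k)R_k$, so $\Delta_k\le1$. Within an excursion, $R_{k+1}\le a(x_k)R_k$, so

$$\Delta_k\ge(e^\eta\Gamma(x_k))^{-1}\ge L/L_1.\tag{5.2}$$

If an excursion $I$ starts at scale ρ, then $\prod_Ia(x_k)\ge1$. Since $a\le L_1$, it follows that

$$\Delta_I=\prod_{k\in I}|f'(x_k)|,\qquad \ell(x_k)\le|I|\log L_1\quad(k\in I).\tag{5.3}$$

**Step 2: reduction to a single run.** We shall choose $T$ in Step 4, independently of ε. Put $K=T\log L_1$ and assume $l_\varepsilon>T$. Call an excursion *long* if its length exceeds $T$. By (5.3), $\ell_K$ vanishes on the other excursions.

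Sum the identity
$$\ell(x_k)=\log L-\log\Delta_k+\log(R_k/R_{k+1})$$
over the passive times and the long excursions. The last terms add up to $\log(R_1/R_{n+1})\le0$, because each omitted excursion begins and ends at scale ρ. Let $n_0$ be the number of passive times, and $m(I)$ the total length of the long excursions in a run $I$. By (5.2),
$$\sum_k\ell_K(x_k)\le\Big(n_0+\sum_{\text{runs}}m(I)\Big)\log L_1-\sum_{\text{passive}}\log\Delta_k.$$
Since $\beta\le s$, and $\Delta_k\le1$ at passive times, we obtain

$$D_n^s\,e^{\beta\sum\ell_K(x_k)}\le(\rho/\varepsilon')^s\,e^{Pn_0/2}\prod_{\text{runs}}\Delta_I^s\,e^{Pm(I)/2}.\tag{5.4}$$

Let $\mathcal R_l$ be the set of ε-chains $x_1,\dots,x_l$ in $U$ that form a single run. Write Δ and $m$ for the corresponding quantities. We shall prove that, uniformly in $x$ and in small ε,

$$\mathbb E\big[\Delta^se^{Pm/2};\mathcal R_l\mid X_1=x\big]\le Ce^{l(P+O(\eta))}.\tag{5.5}$$

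This suffices. Fix the positions of the runs in (5.4). Each starts at scale ε′, so its points form an element of some $\mathcal R_l$. Apply the Markov property and (5.5) to each run. Runs have length at least $l_\varepsilon$, so for small ε, (2.3) absorbs both the constants and the sum over positions. The result is $C_\varepsilon e^{n(P+O(\eta))}$.

**Step 3: excursions have small entropy.** We claim that the excursions of length $l$ starting at scale ρ are covered by $Ce^{\eta l}$ ρ-tubes. The same holds for those starting at scale ε′ from a given point.

For an excursion $[i,j)$ we construct centres with $|x_k-z_k|\le R_k$. Take $z_i$ from a fixed ρ-net in the first case, and $z_i=x_i$ in the second. Given $z_k$, let $z_k'$ be a point of $\{z_k\}\cup\mathrm{Crit}$ nearest to $x_k$, and put $z_{k+1}=f(z_k')$. For $k+1<j$, Lemma 1(2) and (5.1) give
$$|x_{k+1}-z_{k+1}|\le e^{-\eta}a(x_k)R_k+\varepsilon\le R_{k+1}.$$
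The centres are determined by $z_i$, the times with $z_k'\ne z_k$, and the critical points used at those times. At such a time $x_k$ is within ρ of Crit. For small ρ, (2.2) and (2.3) prove the claim.

**Step 4: proof of (5.5).** Let $q=\lceil1/\eta\rceil$. Choose $1=T_0<T_1<\dots<T_q=T$ inductively. Given $T_p$, write $g^{(p)}=g_{T_p\log L_1}$. Let $B_p\ge1$ exceed the constant in Step 3 and the constant in Lemma 3 for $-tg^{(p)}$. Choose $T_{p+1}$ so large that (2.3) holds with $B=B_p^2$ for intervals longer than $T_{p+1}$.

For each chain in $\mathcal R_l$ there is $p<q$ such that the excursions with length in $(T_p,T_{p+1}]$ have total length at most $\eta l$. Fix $p$ and the positions of the excursions longer than $T_{p+1}$. Let $F$ be the complement of these excursions. Then $m\le l-|F|$.

Use (5.3) on excursions of length at most $T_p$. On the others use (5.2) and Lemma 1(1). Since $g^{(p)}\le\log L$, we get
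$$\Delta^{-t}\le Ce^{O(\eta)l}\exp\Big(-t\sum_{k\in F}g^{(p)}(x_k)\Big).$$
Classify the chains by Lemma 3 on each component of $F$, and by Step 3 on each excursion outside $F$. Each resulting class lies in one ρ-tube. Recall that $\Pi(-tg^{(p)})\le P$. Since $P>0$, we also have $P|F|+Pm/2\le Pl$. Summing over the classes, the positions and $p$ gives

$$\sum_{\text{classes}}\sup\big(\Delta^{-t}e^{Pm/2}\big)\le Ce^{l(P+O(\eta))}.\tag{5.6}$$

On a run, $\Delta=(\varepsilon'/\rho)\prod_k|f'(x_k)|$. So Lemma 2 gives, for each class,
$$\mathbb E[\Delta^2;\text{class}\mid X_1=x]\le C(\varepsilon'/\rho)^2\varepsilon^{-2}e^{\eta l}\le Ce^{\eta l},$$
with $C$ independent of ε. Since $\Delta^s=\Delta^2\Delta^{-t}$, this and (5.6) prove (5.5). ∎

## 6. Proposition 6 for TCE maps

Now $P$ may be negative, and the bound of §5 is too weak. We shadow each noisy path by a true orbit and estimate a sum over true orbits.

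The map $f^m$ sends $B(x,r)$ into $B(f^mx,r_0)$ when $L^mr\le r_0$. So (F5) gives $b\in(0,1]$ such that, for $x\in J$ and $r\le r_0$,

$$\text{every component of }f^{-l}(B(x,r))\text{ has diameter at most }C\theta^lr^b.\tag{6.1}$$

Decrease $r_0$ so that Koebe's distortion theorem applies to the univalent pull-backs of these balls.

### 6.1 Sums over true orbits

Call $y\in f^{-l}(x)$ *$r$-univalent* if $f^l$ is univalent on the component of $f^{-l}(B(x,r))$ containing $y$.

**Lemma 7.** Let $x\in J$ and $r\le r_0$, and let $G$ be the set of $r$-univalent points of $f^{-l}(x)$. With $C$ depending only on $f$ and $t$,
$$\sum_{y\in G}|(f^l)'(y)|^{-t}\le Cr^{-C}e^{lP},\qquad |(f^l)'(y)|^{-t}\le Cr^{-C}e^{-tl\chi_{\inf}}\quad(y\in G).$$

*Proof.* By (F5), $f^k(B(x,r/2))\supset B(f^kx,r_0)$ once $C\theta^k<r/2$. With (F1), this gives $m\le C+C\log(1/r)$ such that $f^m(J\cap B(x,r/2))=J$.

For $y\in G$, let $V_y$ be the pull-back of $J\cap\overline B(x,r/2)$ by the inverse branch through $y$. These sets are compact and disjoint, and $f^{l+m}$ maps each onto $J$. So the points that stay in $\bigcup V_y$ under $f^{l+m}$ form a compact invariant set that factors onto the full shift on $G$.

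Lift the Bernoulli measure with weights $(p_y)$ to an invariant measure, and average it under $f$. By Koebe's theorem, the resulting measure μ satisfies
$$(l+m)h(\mu)\ge-\sum p_y\log p_y,\qquad (l+m)\chi(\mu)\le\sum p_y\log|(f^l)'(y)|+m\log L+C.$$
For the first bound, take $p_y$ proportional to $|(f^l)'(y)|^{-t}$ and use $h(\mu)-t\chi(\mu)\le P$. For the second, take $p_y=1$ for a single $y$ and use $\chi(\mu)\ge\chi_{\inf}$. ∎

Call $z\in J$ *safe* if $\operatorname{dist}(z,f^j(\mathrm{Crit}))\ge cj^{-C}$ for some $c,C>0$ and all $j\ge1$. The other points form a set of Hausdorff dimension zero. Nonempty open subsets of $J$ have positive dimension, so safe points are dense in $J$.

If $z$ is safe, every point of $f^{-n}(z)$ is $r_n$-univalent, with $1/r_n$ polynomial in $n$. By Lemma 7,

$$\sum_{y\in f^{-n}(z)}|(f^n)'(y)|^{-t}\le C_z\,n^{C_z}e^{nP}.\tag{6.2}$$

**Lemma 8.** Let $t<t_+$. There is $\beta_0>0$ such that for every η there is $K'$ for which, at every safe point $z$,
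$$\sum_{y\in f^{-n}(z)}|(f^n)'(y)|^{-t}\exp\Big(\beta_0\sum_{j<n}\ell_{K'}(f^jy)\Big)\le C_ze^{n(P+\eta)}.$$

*Proof.* Put $\omega=P+t\chi_{\inf}>0$ and $\beta_0=\omega/(2+2\log L)$. Fix a small $r$, and write $y_j=f^jy$. Call $j<n$ *good* if $y$ is an $r$-univalent point of $f^{-j}(y_j)$. Thus 0 is good. Declare $n$ good as well. A *gap* is an interval $[i,j)$ between consecutive good times.

*Counting gaps.* We show that, given $y_j$, there are at most $Ce^{\omega l/2}$ possible points $y_i$ for a gap of length $l$.

Choose $N_0$ so that pull-backs of $r$-balls centred in $J$, by at least $N_0$ iterates, have diameter less than $r$. Let $i+N_0\le k<j$. The pull-back of $B(y_k,r)$ along the orbit must contain a critical point at some time in $[i,k)$. Otherwise it would arrive univalently inside $B(y_i,r)$, and $k$ would be good.

Let $k'$ be the largest such time, and $c$ the critical point. Given $y_k$, $k'$ and $c$, the pull-back at time $k'$ is determined. It maps onto $B(y_k,r)$ with degree at most $d$, so there are at most $d$ choices for $y_{k'}$.

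Start with $k=j-1$ and repeat with $k'$ in place of $k$ until $k<i+N_0$. By (6.1), each $y_{k'}$ lies within $Cr^b$ of Crit. By (2.2), the number of possible $y_i$ is at most
$$d^{N_0+1}\sum_{S\subset[i,j),\ |S|\le2d+\sigma l}(2d^2)^{|S|},$$
where σ → 0 as $r\to0$. By (2.3) we can fix $r$, independently of η, so that this is at most $Ce^{\omega l/2}$.

*Close approaches lie in long gaps.* Let $T$ be large, and call a gap *long* if its length exceeds $T$. Choose $K'$ so that $\ell(y_k)>K'$ implies $\operatorname{dist}(y_k,\mathrm{Crit})<rL^{-T}$. Then no time in $(k,k+T]$, other than $n$, is good. So such a $k$ lies in a long gap or in the last gap.

By the second bound of Lemma 7, the sum of ℓ over a gap of length $l$ is at most $l\log L+C$. For the last gap, $C$ is replaced by $C_z\log(2n)$. So for large $T$,
$$\beta_0\sum_{j<n}\ell_{K'}(y_j)\le\frac\omega2\,(\text{total length of long gaps})+C_z\log(2n).$$

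*Summation.* Fix the positions of the long gaps, and sum over preimages from time $n$ backwards. Each complementary interval ends at a good time. By Lemma 7, such an interval of length $l$ contributes at most $Ce^{lP}$. A long gap of length $l$ contributes at most
$$Ce^{\omega l/2}\cdot e^{-tl\chi_{\inf}}\cdot e^{\omega l/2}=Ce^{lP}.$$
The last interval costs an additional factor polynomial in $n$. The constants $C$ do not depend on $T$ or $z$. For large $T$, (2.3) therefore bounds the sum over positions as claimed. ∎

### 6.2 Shadowing

**Lemma 9.** Let η and then ρ be small. There is $\rho_1>0$ such that for small ε the following holds. Let $x_1,\dots,x_n$ be an ε-chain, and let $y_n\in J$ with $|x_n-y_n|\le\rho_1$. Define $y_j$ backwards as a preimage of $y_{j+1}$ nearest to $x_j$. Then $\delta_j=|x_j-y_j|$ is at most ρ for all $j$. Moreover $\delta_j\le\varepsilon^{b/2}$ for $j\le n-N_\varepsilon$, where $N_\varepsilon$ does not depend on the chain or on $n$.

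*Proof.* We may assume $\theta_1=\theta e^{2\eta}<1$. Let $i<j$. Suppose that $\delta_k\le\rho$ for $i\le k<j$, that $\delta_k\ge\varepsilon/\eta$ for $i<k<j$, and that $\delta_j+\varepsilon\le r_0$.

By Lemma 1(3), for $u\le1$,
$$f(B(y_k,u\delta_k))\subset B\big(y_{k+1},\,u\Gamma(y_k)(\delta_{k+1}+\varepsilon)\big).$$
Iterate this, starting with $u=\prod_{i\le k<j}((1+\eta)\Gamma(y_k))^{-1}$. We find that $f^{j-i}$ maps $B(y_i,u\delta_i)$ into $B(y_j,\delta_j+\varepsilon)$. By (6.1) and Lemma 1(1),

$$\delta_i\le C\theta_1^{\,j-i}(\delta_j+\varepsilon)^b.\tag{6.3}$$

The map $f$ is open and the sphere is compact. So there is $\rho'\le\min(\rho,r_0/2)$ such that any point within $2\rho'$ of $f(x)$ has a preimage within ρ of $x$. Take $\varepsilon,\rho_1\le\rho'$. We prove $\delta_i\le\rho'$ by downward induction.

If this holds at all later times, then $\delta_i\le\rho$ by the choice of ρ′. Let $j>i$ be the first time with $\delta_j<\varepsilon/\eta$, or $j=n$ if there is none. Then (6.3) gives
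$$\delta_i\le C\max\{\varepsilon^b,\ \theta_1^{\,n-i}(\rho_1+\varepsilon)^b\}.$$
This is at most ρ′ when $\rho_1$ and ε are small, which closes the induction. The same inequality gives the last assertion. ∎

### 6.3 Completion of the proof

Let $\beta=\min(1/d,\ b\beta_0/8d)$ if $t<t_+$, and β = 0 otherwise.

**Step 1: a truncated estimate.** We first prove Proposition 6 with $\ell_K$ replaced by
$$\bar\ell_\varepsilon=\min(\ell_K,\ 2d\log(1/\varepsilon)).$$

Fix η. Take ρ small enough for Lemmas 1, 2, 4 and 9. Let $Y$ be a finite set of safe points that is $(\rho_1/2)$-dense in $J$.

Every orbit that stays in $\overline U$ lies in $J$, because the Fatou set consists of attracting basins. By compactness there is $N$ such that, for small ε, $X_1,\dots,X_{n+N}\in U$ implies $\operatorname{dist}(X_n,J)\le\rho_1/2$. The truncated weight of each step is at most $C_\varepsilon$. So it suffices to bound the expected weight of the first $n$ steps on this event.

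Lemma 9 gives a shadowing orbit with $y_n\in Y$. For $y\in f^{-(n-1)}(Y)$, let $E_y$ be the event that the path lies in $U$ and has such a shadow with $y_1=y$. By Lemma 1(3), Lemma 4(a) applies with $a_j=|f'(y_j)|/\Gamma(y_j)$. Hence
$$\mathbb P_x(E_y)\le C_\varepsilon e^{O(\eta)n}|(f^{n-1})'(y)|^{-2}.$$
The event $E_y$ lies in a ρ-tube. Hölder's inequality and Lemma 2 give

$$\mathbb E_x[D_n^s;E_y]\le\mathbb E_x[D_n^2;E_y]^{s/2}\,\mathbb P_x(E_y)^{t/2}\le C_\varepsilon e^{O(\eta)n}|(f^{n-1})'(y)|^{-t}.\tag{6.4}$$

If β = 0, summing with (6.2) finishes the proof.

Otherwise, let $j\le n-N_\varepsilon$ and suppose $u=\bar\ell_\varepsilon(X_j)>0$. For small ε we then have $K<u\le2d\log(1/\varepsilon)$. Since $|f'|$ is Lipschitz,
$$|f'(y_j)|\le Le^{-u}+C\varepsilon^{b/2}\le Ce^{-bu/4d}.$$
For large $K$ this gives $\ell(y_j)\ge bu/8d>K'$, with $K'$ from Lemma 8. Consequently
$$\beta\sum_{j\le n}\bar\ell_\varepsilon(X_j)\le\beta_0\sum_{j<n}\ell_{K'}(y_j)+C_\varepsilon.$$
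Now (6.4) and Lemma 8 prove the truncated estimate.

**Step 2: removing the truncation.** Fix an open set $U'\supset\overline U$ whose closure contains no attracting periodic point. Put $\varepsilon_1=\varepsilon+2(L+1)\varepsilon^2$. We compare with Step 1 for $U'$ and noise $\varepsilon_1$.

Near a critical point $c$ of local degree $k\le d$, we have $|f'(x)|\asymp|x-c|^{k-1}$. So for small ε, $\ell_K=\bar\ell_{\varepsilon_1}$ outside $B(\mathrm{Crit},\varepsilon^2)$. On $B(c,\varepsilon^2)$, put $W=\varepsilon^{-2\beta(k-1)}$. There $e^{\beta\bar\ell_{\varepsilon_1}}\ge W/C$, and $e^{\beta\ell_K}\le CW\varepsilon^2/|x-c|$ because $\beta\le1/d$. Therefore

$$\int_{B(c,\varepsilon^2)}|f'|^se^{\beta\ell_K}\,dA\le C\int_{B(c,\varepsilon^2)}|f'|^se^{\beta\bar\ell_{\varepsilon_1}}\,dA.\tag{6.5}$$

Write the expectation in Proposition 6 as an integral over ε-chains. On their supports, the transition densities for ε and $\varepsilon_1$ both equal $(\pi\varepsilon^2)^{-1}(1+O(\varepsilon))$.

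Fix which coordinates lie in which balls $B(c,\varepsilon^2)$, and fix the values of all other coordinates. If one choice of the free coordinates gives an ε-chain in $U$, then every choice gives an $\varepsilon_1$-chain in $U'$. By (2.2) there are then at most $2d+\sigma n$ free coordinates, where σ → 0 as ε → 0.

Apply (6.5) in each free coordinate, integrate over the others, and sum over the choices. For small ε, the untruncated expectation is at most $Ce^{\eta n}$ times the truncated expectation for $(\varepsilon_1,U')$. By Step 1 it is at most $C_\varepsilon e^{n(P+O(\eta))}$. This completes the proof of Proposition 6. ∎
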